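# Learning tensor networks from single-site measurements: An application to the tomography of projected entangled pair states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Projected entangled pair states (PEPS) are a standard model of quantum many-body systems in two or more dimensions. Their one-dimensional versions can be learned from measurements in polynomial time, but the known algorithms rely on the absence of cycles. We propose a method, `BondNet`, for networks with cycles. It fits the two ends of every edge jointly, under a symmetry constraint that makes the local fits compatible. The method covers injective PEPS on an unknown graph of bounded degree, and normal PEPS on a periodic cubic lattice of any fixed dimension. For fixed local dimensions and condition number, it recovers the tensors of a $p$-site state to constant accuracy from $O(\log p)$ copies. It recovers the state to trace distance $\varepsilon$ from $O(p/\varepsilon^2)$ copies, which is optimal. It uses single-site measurements and polynomial classical time, and needs no spectral gap or decay of correlations. We apply the approach to randomly perturbed PEPS and to hidden Markov random fields with unknown noise.

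## 1. Introduction

Tomography is the task of inferring a quantum state from measurements on independent copies. If each of $p$ sites is measured separately on each of $n$ copies, the data form an $n\times p$ matrix of categorical outcomes. A general state has exponentially many parameters, so a structured model is required.

A PEPS (Verstraete and Cirac 2004) places a small tensor at each vertex of a graph and contracts the tensors along the edges. It is the quantum counterpart of a Markov random field, and its normalizing constant is similarly intractable. Local expectations can be hard to compute even when every tensor is injective with a constant condition number (Harley et al. 2025). We ask whether the tensors can nevertheless be learned in polynomial time.

On a chain the answer is yes (Cramer et al. 2010; Baumgratz et al. 2013). The higher dimensional problem is discussed in the survey of Anshu and Arunachalam (2024), and the guarantees we know of are as follows. Polynomially many copies suffice if one searches exhaustively, using for example the fidelity estimates of Huang et al. (2020). Treating a square lattice as a chain takes time exponential in $\sqrt p$. Exact local marginals determine an injective PEPS through its parent Hamiltonian (Pérez-García et al. 2008), but the usual robust form of this argument needs a spectral gap and does not produce tensors. Polynomial-time algorithms exist for outputs of shallow unitary circuits on lattices (Landau and Liu 2025; Kim et al. 2024), which have no long-range correlations. They also exist for thermal states at constant temperature (Bakshi et al. 2024; Chen et al. 2025; Bergamaschi 2026), which are a different, full-rank, family.

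In this paper we give a polynomial-time algorithm, `BondNet`, for injective and normal PEPS. To our knowledge it is the first, with or without a gap. Its output has the same graph and bond dimension as the truth, and its sample size is optimal in $p$ and $\varepsilon$. Its cost is polynomial in the condition number. As a consequence, an arbitrary lattice PEPS of fixed bond dimension becomes learnable after an inverse polynomial random perturbation of its tensors.

`BondNet` has a parallel in the `LogitNet` method of Wang, Chao and Hsu (2009) for binary networks. They replace the likelihood by local regressions, and require the two regressions at the ends of an edge to share one coefficient. This symmetry makes the fitted conditionals compatible with a joint distribution. For PEPS, separately estimated local constraints are in general satisfied by no state at all. We therefore fit operators at the two ends of an edge together, and require them to have the same effect on the state. The correspondence between such pairs and matrices inserted on the edge is due to Molnár et al. (2018), who used it to prove that normal tensors are unique up to a change of basis. We make it quantitative, derive an estimator from it, and show that the local errors accumulate like $\sqrt p$ rather than $p$.

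Section 2 presents the model, the algorithm and its tuning. Section 3 gives matching bounds on the sample size, and Section 4 gives two applications. Section 5 discusses limitations. All proofs are in the Supplementary Appendices.

## 2. Methods

### 2.1 `BondNet` Model and Loss Function

Let $\mathcal G=(V,E)$ be a simple graph with $p\ge2$ vertices. Fix a site dimension $m\ge2$ and a bond dimension $D\ge2$. Each vertex carries a linear map $A_v:(\mathbb C^D)^{\otimes \deg v}\to\mathbb C^m$ with $\|A_v\|_F=1$. For $S\subseteq V$, let $\partial S$ be the set of edges with exactly one end in $S$. Feeding $\phi=\sum_{i=1}^D|i\rangle\otimes|i\rangle$ into every edge inside $S$ gives a map

$$A_S:(\mathbb C^D)^{\otimes\partial S}\to(\mathbb C^m)^{\otimes S}.$$

The state is $\psi=A_V/\|A_V\|$, and $\rho_S$ is its reduced density matrix on $S$. We consider two designs, each with a family of vertex sets called *cells*.

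- **Design I (injective PEPS).** The graph is unknown and has degree at most $\Delta$. The cells are the single vertices.
- **Design II (normal PEPS).** The graph is the torus $(\mathbb Z/\ell\mathbb Z)^k$, where $\ell\ge6L$ is a multiple of $L$. The cells are all cubes of side $L$. This design allows the sites to be qubits.

We assume that, for a known $\kappa\ge2$,

$$\|A_Rx\|\ge\|x\|/\kappa\qquad\text{for every cell }R\text{ and every }x. \tag{1}$$

Throughout, $C$ denotes a quantity $\kappa^c$, where $c$ depends only on $(m,D,\Delta)$ or $(m,D,k,L)$ and may change from line to line. Unmarked matrix norms are operator norms, and $A^+$ is the pseudoinverse.

For each edge $e=uv$ we choose disjoint cells $R(e,u)\ni u$ and $R(e,v)\ni v$ that are joined by no edge other than $e$. Their union is $S_e$. For each vertex $u$ we choose a set $S_u$ that contains $u$ and all the cells $R(uv,v)$.

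In Design I, take $R(e,v)=\{v\}$ and let $S_u$ be the closed neighborhood of $u$. In Design II, when $v-u$ is a positive coordinate vector, take

$$R(e,v)=v+\{0,\dots,L-1\}^k,\qquad R(e,u)=u-\{0,\dots,L-1\}^k,$$

and let $S_u=u+\{-L,\dots,2L-1\}^k$ for every $u$. We call the sets $R(e,v)$, $S_e$ and $S_u$ *patches*. In Design I, all sets of one or two vertices also count as patches.

**Proposition 1.** *For every patch $S$, the matrix $\rho_S$ has the same range as $A_S$. Its rank is $D^{|\partial S|}$, and its nonzero eigenvalues are at least $1/C$.*

The proof is in Supplementary Appendix A. Let $\Pi_S$ be the orthogonal projector onto this range. Although $\rho_S$ depends on the whole network, $\Pi_S$ depends only on the tensors in $S$. It plays the part of a conditional distribution. In Design I it also reveals the graph:

$$uv\in E\iff \operatorname{rank}\rho_{\{u,v\}}<\operatorname{rank}\rho_u\cdot\operatorname{rank}\rho_v. \tag{2}$$

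Fix an ordering $(u,v)$ of the ends of each edge $e$, and write $R=R(e,v)$ and $R'=R(e,u)$. For operators $O$ on $R$ and $O'$ on $R'$, define the joint loss

$$l_e(O,O')=\|(O\otimes I-I\otimes O')\Pi_{S_e}\|_F^2+\|O-\Pi_RO\Pi_R\|_F^2+\|O'-\Pi_{R'}O'\Pi_{R'}\|_F^2. \tag{3}$$

For a $D\times D$ matrix $X$ acting on the index of $e$, put

$$\pi_v(X)=A_R(X\otimes I)A_R^+,\qquad \pi_u(X)=A_{R'}(X\otimes I)A_{R'}^+.$$

**Proposition 2.** *The null space of the quadratic form $l_e$ is*

$$\mathcal N_e=\{(\pi_v(X),\pi_u(X^T)):X\in\mathbb C^{D\times D}\},$$

*and the nonzero eigenvalues of $l_e$ are at least $1/C$.*

The proof is in Supplementary Appendix B. Thus the two ends share one coefficient matrix, up to transposition. This is the analogue of the constraint $\beta_{rs}=\beta_{sr}$ in `LogitNet`.

### 2.2 Model Fitting

Every site is measured with a fixed informationally complete measurement $\{H_y\}$. This means that there are Hermitian matrices $\tau_y$ with $\sum_y\operatorname{tr}(O\tau_y)H_y=O$ for all $O$. For qubits one can use a random Pauli basis. If copy $t$ gives outcomes $y_{tv}$, then

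$$\tau_S^{(t)}=\bigotimes_{v\in S}\tau_{y_{tv}},\qquad \widehat\rho_S=\frac1n\sum_{t=1}^n\tau_S^{(t)}$$

are unbiased for $\rho_S$. By Hoeffding's inequality, with probability at least $0.99$,

$$\|\widehat\rho_S-\rho_S\|\le C\sqrt{(\log p)/n}\quad\text{for all patches }S. \tag{4}$$

The algorithm uses rank-one matrices $X$ to cut the edges around a vertex, and then reads off the tensor there. It requires some *references*, which are chosen in Section 2.3. These are $2D$ pairs of operators for each edge, and basis vectors $|s\rangle$ on $S_u\setminus\{u\}$ and $|s'\rangle$ on $S_u$ for each vertex.

1. For each patch, let $\widehat\Pi_S$ project onto the $D^{|\partial S|}$ leading eigenvectors of $\widehat\rho_S$.

2. For each edge, form (3) with these projectors. Project the reference pairs orthogonally onto the span of its $D^2$ lowest eigenvectors. Call the results $(O_i,O_i')$ and $(Q_i,Q_i')$, for $i=1,\dots,D$.

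3. Let $\Gamma$ be the circle $|z-1|=1/2$. Compute the Riesz projector $P=(2\pi\mathrm i)^{-1}\oint_\Gamma(z-O_1)^{-1}dz$, and likewise $P'$ from $O_1'$. With $r=D^{|\partial R|-1}$, set
$$g_{ji}=\operatorname{tr}(PQ_jO_i)/r,\qquad F_{e,u}(i)=\sum_j(g^{-1})_{ij}PQ_j,\qquad F_{e,v}(i)=P'O_i'.$$
Note that $F_{e,u}$ acts on $R(e,v)$, and $F_{e,v}$ acts on $R(e,u)$.

4. For each vertex $u$, with incident edges $e_1,\dots,e_d$, return
$$\widehat A_u|i_1,\dots,i_d\rangle=(I_u\otimes\langle s|)\,F_{e_1,u}(i_1)\cdots F_{e_d,u}(i_d)\,\widehat\Pi_{S_u}|s'\rangle .$$

All of these matrices have bounded size. The full network is never contracted.

### 2.3 Reference Selection

We set aside an independent pilot sample of $C\log p$ copies. In Design I we first estimate the graph from (2), counting the eigenvalues that exceed half the lower bound in Proposition 1.

For each edge we then search a grid of mesh $\eta$ over reference pairs of norm at most $K$. We accept the first choice for which Steps 1–3, run on the pilot sample, give

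$$\sup_{z\in\Gamma}\|(z-O_1)^{-1}\|\le K,\quad \sup_{z\in\Gamma}\|(z-O_1')^{-1}\|\le K,\quad \operatorname{rank}P=r,\quad\|g^{-1}\|\le2. \tag{5}$$

Finally, we choose $(s,s')$ to maximize the pilot value of $\|\widehat A_u\|_F$.

Tensors can be identified only up to scalars and changes of basis on the edges. We call $(B_u)$ *equivalent* to $(A_u)$ if

$$B_u=c_uA_u\bigotimes_{e\ni u}G_{e,u},\qquad G_{e,v}G_{e,u}^T=I,\qquad\|G_{e,u}\|\le C,\qquad 1/C\le|c_u|\le C .$$

Equivalent tensors define the same state, up to a phase.

**Proposition 3.** *There are $K\le C$ and $\eta\ge1/C$ for which the following holds. Suppose every pilot estimate is within $\eta$ of $\rho_S$. Then the search succeeds. With the selected references, Steps 1–4 are defined for all Hermitian inputs within $\eta$ of $(\rho_S)$, and on that set each $\widehat A_u$ has first and second derivatives bounded by $C$. At the exact input $(\rho_S)$, the output is equivalent to $(A_u)$.*

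The proof is in Supplementary Appendix C. The grid has bounded dimension, so the search costs $C$ operations per edge.

## 3. Sample Size Studies

### 3.1 Upper Bound

The next proposition is the main result.

**Proposition 4.** *Assume (1), in either design. Run `BondNet` with a pilot sample of $C\log p$ copies and a main sample of $n\ge C\log p$ copies. With probability at least $0.9$:*

*(a) in Design I, the graph is recovered exactly;*

*(b) $\max_u\|\widehat A_u-B_u\|\le C\sqrt{(\log p)/n}$ for some tensors $(B_u)$ equivalent to $(A_u)$;*

*(c) if $n\ge Cp/\varepsilon^2$ with $0<\varepsilon<1$, then the PEPS with tensors $(\widehat A_u)$ is within trace distance $\varepsilon$ of $\psi$.*

*The algorithm uses $Cnp$ operations on matrices of bounded size, and a further $Cp^2\log p$ to find the graph in Design I.*

The proof is in Supplementary Appendix D. Summing the errors in (b) would require about $p^2/\varepsilon^2$ copies. The improvement in (c) arises because each first-order error has mean zero given all distant outcomes, however strongly the state is correlated. Pseudo-likelihood scores have the same property (Besag 1975; Comets and Janžura 1998).

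### 3.2 Lower Bound

**Proposition 5.** *Consider Design I on a known $\Delta$-regular graph, with $m=D^\Delta$ and $\kappa\ge\sqrt m$. For $\varepsilon\le\varepsilon_0(D)$, any procedure that attains trace distance $\varepsilon$ with probability $0.9$ for all such states needs $n\ge|E|/(300\varepsilon^2)$ copies. This holds even if it measures all copies jointly.*

The proof, a standard Assouad argument, is in Supplementary Appendix E.

## 4. Applications

### 4.1 Randomly Perturbed Lattice States

Generic PEPS are known to be normal (see Jia and Capel 2024). Since our bounds are polynomial in $\kappa$, a quantitative form of this fact gives a smoothed guarantee with no condition on the starting tensors.

**Proposition 6.** *In Design II let $L=2k\lceil\log_mD\rceil$. Let $A_v$ be the normalization of $A_v^0+\sigma Z_v$. Here the $A_v^0$ are arbitrary with $\|A_v^0\|_F\le1$, the entries of the $Z_v$ are independent standard complex Gaussians, and $0<\sigma\le1$. With probability at least $0.99$, condition (1) holds with $\kappa=(p/\sigma)^c$, where $c=c(m,D,k)$. On this event `BondNet` learns the perturbed state, as a PEPS of bond dimension $D$, with copies and time polynomial in $p$, $1/\sigma$ and $1/\varepsilon$.*

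The proof is in Supplementary Appendix F.

### 4.2 Hidden Markov Random Fields

The same joint fit applies to classical data with unknown misclassification rates. Let $X\in\{1,\dots,m\}^p$ have law proportional to $\prod_{uv\in E}\Phi_{uv}(x_u,x_v)$. We observe only $Y$, whose coordinates are independent given $X$, with $\Pr(Y_v=y\mid X)=M_v(y,X_v)$. All the $m\times m$ matrices $\Phi_{uv}$ and $M_v$ are unknown.

Spectral methods learn such models on chains and trees (Mossel and Roch 2006; Hsu et al. 2012). On graphs with cycles, earlier guarantees assume known noise (Goel et al. 2019), small noise (Bresler et al. 2013), or several conditionally independent views of the hidden variables (Chaganty and Liang 2014). We need none of these.

**Proposition 7.** *Let $\mathcal G$ be known and have degree at most $\Delta$. Suppose every vertex $b$ has two neighbors whose closed neighborhoods meet only in $b$. Suppose the entries of each $\Phi_{uv}$ lie in $[1/\kappa,1]$, and every $\Phi_{uv}$ and $M_v$ has smallest singular value at least $1/\kappa$. From $n\ge C\log p$ samples of $Y$, a polynomial-time algorithm returns a hidden Markov random field on $\mathcal G$ for which the following holds with probability at least $0.9$. After relabeling hidden states, every $M_v$ is estimated to within $C\sqrt{(\log p)/n}$, and the law of $(X,Y)$ to within total variation distance $Cp\sqrt{(\log p)/n}$.*

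The graph condition holds for cubic tori of side at least five. It also holds for graphs of girth at least five and minimum degree at least two. The proof is in Supplementary Appendix G.

## 5. Final Remarks

Requiring the two ends of each edge to agree reduces the learning of injective and normal PEPS to linear algebra on patches of bounded size. The resulting estimator has the optimal sample size, whether or not the network can be contracted efficiently.

Two limitations remain. First, the local dimensions and the cell size are treated as fixed. The constants grow quickly with them, and we make no claim about practical performance. Second, condition (1) excludes topologically ordered PEPS, whose tensors are injective only on a subspace. Extending (3) to that case is a natural next problem.

## Supplementary Appendix A: Proof of Proposition 1

*Insertion.* For any cell $R$ and any $e\in\partial R$, put $\pi(X)=A_R(X\otimes I)A_R^+$, where $X$ acts on the index of $e$. By (1), $A_R^+A_R=I$. Hence $\pi$ is multiplicative, and

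$$\pi(X)A_R=A_R(X\otimes I),\qquad \|X\|/C\le\|\pi(X)\|\le C\|X\| .$$

So $\pi(X)$ inserts $X$ on the edge $e$ of any network that contains $R$. Several insertions can be made in succession, even from overlapping cells, provided no modified edge lies inside a cell that is used.

*Geometry.* Every patch $S$ is a disjoint union of cells. We claim that every outside neighbor $w$ of $S$ lies in a cell disjoint from $S$. This is immediate in Design I.

In Design II, $S$ is the set of lattice points in a union of real axis-parallel boxes with a common point $z$. For $S_e$, take $z$ to be the midpoint of $e$. Choose the cell with corner $w$ that extends away from $z$ in every coordinate. If it contained a point $y\in S$, then $w$ would lie coordinatewise between $z$ and $y$, and hence in $S$. This proves the claim. There is no wrap-around because $\ell\ge6L$.

*Eigenvalues.* The map $A_S$ is the tensor product of the maps of its cells, with $\phi$ fed into the edges between them. Its singular values therefore lie in $[1/C,C]$.

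View $\psi$ as a matrix with rows indexed by $S$ and columns by $V\setminus S$. It factors as $A_SJ$, where $J$ is the rescaled network on $V\setminus S$. Since $\|\psi\|=1$, some row $\langle a|J$ has norm at least $1/C$.

For any row index $b$, the matrix $|b\rangle\langle a|$ is a tensor product over the edges of $\partial S$. We can insert it using cells disjoint from $S$, and no edge of $\partial S$ lies inside such a cell. Thus $|b\rangle\langle a|J=JO_b$ with $\|O_b\|\le C$. For any vector $x$ this gives

$$|x_b|\,\|\langle a|J\|\le C\|x^*J\|\quad\text{for all }b .$$

Hence $JJ^*\succeq I/C$, and the proposition follows from $\rho_S=A_SJJ^*A_S^*$. ∎

## Supplementary Appendix B: Proof of Proposition 2

Pairs in $\mathcal N_e$ have zero loss, because $(X\otimes I)\phi=(I\otimes X^T)\phi$. It suffices to show that a pair with loss $\delta^2$ is within $C\delta$ of $\mathcal N_e$.

Put $U=A_R^+OA_R$ and $U'=A_{R'}^+O'A_{R'}$. By the last two terms of (3), $O$ is within $\delta$ of $A_RUA_R^+$, and $O'$ is within $\delta$ of $A_{R'}U'A_{R'}^+$. Multiply the first residual in (3) by $A_R^+\otimes A_{R'}^+$ on the left and by $A_{S_e}$ on the right. Since $e$ is the only edge between the two cells,

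$$\|(U\otimes I-I\otimes U')(\phi\otimes I)\|\le C\delta ,$$

where $\phi$ occupies the two indices of $e$.

Write $U=\sum_{a,b}U_{ab}\otimes|a\rangle\langle b|$ and $U'=\sum_{c,d}U'_{cd}\otimes|c\rangle\langle d|$, with the first factors acting on $e$. The blocks of the last display give

$$\|1_{c=d}\,U_{ab}-1_{a=b}\,(U'_{cd})^T\|\le C\delta\quad\text{for all }a,b,c,d .$$

Let $X=U_{11}$. Taking $a=b=1$ shows that $\|U'-X^T\otimes I\|\le C\delta$. Taking $c=d=1$ then shows that $\|U-X\otimes I\|\le C\delta$. ∎

## Supplementary Appendix C: Proof of Proposition 3

*Stability.* Suppose a resolvent is bounded by $K$ on a contour. A perturbation of size at most $1/(2K)$ keeps it bounded by $2K$ and preserves the rank of the Riesz projector. The first two derivatives of the projector are then bounded by a polynomial in $K$. The same bounds hold for a matrix inverse.

The projectors in Steps 1 and 2 are Riesz projectors with gaps at least $1/C$, by Propositions 1 and 2. Each output is a composition of boundedly many such projectors, inverses and polynomial maps. Consequently, for any $K\le C$ and all small enough $\eta=1/C$, the following holds. If (5) is true at one input within $\eta$ of the truth, then it is true at all such inputs with its bounds doubled. The first two derivatives in the inputs and the references are then at most $C$. This bound does not grow when $\eta$ is decreased.

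*The search succeeds.* Consider the reference pairs in $\mathcal N_e$ given by $|i\rangle\langle1|$ for $(O_i,O_i')$ and by $|1\rangle\langle j|$ for $(Q_j,Q_j')$. At the exact input, $O_1$ and $O_1'$ are idempotents of norm at most $C$, the rank of $P$ is $r$, and $g=I$. Choose $K$ to be twice a bound on the norms of these references and on the two resolvents. By stability, the nearest grid point satisfies (5) on the pilot sample.

*The cutting operators.* Now take any accepted references and the exact input. By Proposition 2,

$$O_i=\pi_v(X_i),\qquad O_i'=\pi_u(X_i^T),\qquad Q_j=\pi_v(Y_j),$$

for some matrices $X_i,Y_j$ of norm at most $C$. Let $P_0$ be the Riesz projector of $X_1$ for $\Gamma$. Since $0$ lies outside $\Gamma$, we have $P=\pi_v(P_0)$ and $P'=\pi_u(P_0^T)$. The rank condition gives $P_0=ab^T$ with $b^Ta=1$, and we may take $1\le\|a\|=\|b\|\le C$.

Let $\mathbf X$ have columns $X_ia$ and let $\mathbf Y$ have columns $Y_j^Tb$. Since $\operatorname{tr}\pi_v(X)=r\operatorname{tr}X$, we have $g=\mathbf Y^T\mathbf X$. Put $G_{e,v}=\mathbf X$ and $G_{e,u}=\mathbf Y(g^{-1})^T$. These have norm at most $C$, they satisfy $G_{e,v}G_{e,u}^T=I$, and

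$$F_{e,u}(i)=\pi_v\big(a\,(G_{e,u}|i\rangle)^T\big),\qquad F_{e,v}(i)=\pi_u\big(b\,(G_{e,v}|i\rangle)^T\big).$$

Thus, at either end $w$ of $e$, the operator $F_{e,w}(i)$ cuts the edge. It feeds $G_{e,w}|i\rangle$ to $w$. To the other end it feeds a vector $z_e\in\{a,b\}$ that does not depend on $i$.

*Reading the tensor.* Fix a vertex $u$, and let $F(\mathbf i)$ be the product of operators in Step 4. None of the cells used contains $u$, so the insertions can be made in succession. Since $\Pi_{S_u}=A_{S_u}A_{S_u}^+$,

$$F(\mathbf i)\Pi_{S_u}=\big(A_u^G|\mathbf i\rangle\big)\otimes N,\qquad A_u^G=A_u\bigotimes_{e\ni u}G_{e,u},$$

for a matrix $N$ that does not depend on $\mathbf i$. The exact output is therefore $\langle s|N|s'\rangle A_u^G$. We have $1/C\le\|A_u^G\|\le C$, and so $\|N\|\le C$.

For a lower bound, let $Z_{e,i}=(G_{e,u}^T)^{-1}|i\rangle z_e^*/\|z_e\|^2$. Then $\sum_iZ_{e,i}\,z_e(G_{e,u}|i\rangle)^T=I$. Inserting these matrices from the same cells and summing restores every edge. Hence

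$$\Pi_{S_u}=\sum_{\mathbf i}F'(\mathbf i)F(\mathbf i)\Pi_{S_u}\quad\text{with }\|F'(\mathbf i)\|\le C,$$

and some entry of $N$ has modulus at least $1/C$. By stability, after decreasing $\eta$, the pair $(s,s')$ selected on the pilot sample also has $|\langle s|N|s'\rangle|\ge1/C$. ∎

## Supplementary Appendix D: Proof of Proposition 4

By (4), the pilot sample has accuracy $\eta$ with probability at least $0.99$. Condition on such a pilot sample. Part (a) follows from (2) and Proposition 1. Let $(B_u)$ be the output at the exact input. Part (b) follows from (4) and Proposition 3. The operation count is immediate. We prove (c) in four steps.

*Step 1: local errors as operators.* Partition $V$ into cells. In this appendix $R$ ranges over that partition. Equivalence implies that $B_R$ is injective with $\|B_R^+\|\le C$. Set

$$T_R=I+(\widehat A_R-B_R)B_R^+ .$$

Then $\widehat A_R=T_RB_R$, so $\widehat A_V$ is a nonzero multiple of $(\bigotimes_RT_R)\psi$.

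The matrix $T_R$ depends on boundedly many patches. Let $U(R)$ be their union, and let $\xi_R$ be the largest error $\|\widehat\rho_S-\rho_S\|$ among them. Then $\mathbb E\xi_R^2\le C/n$. When $\xi_R\le\eta$, Taylor's theorem gives

$$\|T_R-I-\Lambda_R\|\le C\xi_R^2,\qquad\Lambda_R=\frac1n\sum_{t=1}^n\Lambda_R^{(t)}. \tag{6}$$

Here $\Lambda_R^{(t)}$ is the derivative of $T_R$ at the truth in the direction $(\tau_S^{(t)}-\rho_S)_S$. It has Frobenius norm at most $C$, and it depends only on the outcomes of copy $t$ in $U(R)$.

*Step 2: conditional centering.* The data enter only through the $\widehat\Pi_S$. The derivative of $\widehat\Pi_S$ in a Hermitian direction $\Xi$ is $\Pi_S^\perp\Xi\rho_S^+$ plus its adjoint, where $\Pi_S^\perp=I-\Pi_S$. Since $\Pi_S^\perp\rho_S=0$, the matrix $\Lambda_R^{(t)}$ is a real-linear function of the matrices $\Pi_S^\perp\tau_S^{(t)}$.

Let $h$ be any function of the outcomes of copy $t$ outside $S$, and put $H_h=\sum_yh(y)\bigotimes_{v\notin S}H_{y_v}$. For every operator $O$ on $S$,

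$$\mathbb E\big[h\operatorname{tr}(O\Pi_S^\perp\tau_S^{(t)})\big]=\langle\psi,(O\Pi_S^\perp\otimes H_h)\psi\rangle=0,$$

because $\Pi_S^\perp\psi=0$. It follows that

$$\mathbb E\big[\Lambda_R^{(t)}\mid y_{tv},\ v\notin U(R)\big]=0. \tag{7}$$

*Step 3: a product over copies.* Define the independent, identically distributed operators

$$W_t=\bigotimes_R\big(I+\Lambda_R^{(t)}/n\big),\qquad\text{and let }W=W_n\cdots W_1 .$$

Call two cells adjacent if their sets $U(R)$ intersect. This relation has degree at most a constant $d_0\ge1$. There are at most $p\,d_0^{2j}$ connected families of $j$ cells, since each is traced by a walk of length less than $2j$.

Write $W_t^*W_t=\bigotimes_R(I+Z_R)$. The matrix $Z_R$ has a part linear in $\Lambda_R^{(t)}$ and its adjoint, of norm at most $C/n$, and a quadratic part, of norm at most $C/n^2$. Expand the product over families of cells. If a cell is adjacent to no other cell of its family, then by (7) its linear part contributes nothing to the expectation.

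The expectation of each term is therefore bounded in norm by a product over the connected components of its family. A component of size one contributes $C/n^2$, and a component of size $j\ge2$ contributes $(C/n)^j$. For $n\ge C$ we obtain

$$\|\mathbb EW_t^*W_t-I\|\le\exp\Big(\frac{Cp}{n^2}+p\sum_{j\ge2}\Big(\frac{Cd_0^2}{n}\Big)^j\Big)-1\le e^{Cp/n^2}-1 .$$

The same argument gives this bound for $\|\mathbb EW_t-I\|$. By independence, $\mathbb E\|W\psi\|^2\le e^{Cp/n}$ and $\|\mathbb EW-I\|\le e^{Cp/n}-1$. Hence, for $n\ge Cp$,

$$\mathbb E\|W\psi-\psi\|^2\le3(e^{Cp/n}-1)\le Cp/n. \tag{8}$$

*Step 4: comparison with the estimator.* We have $W=\bigotimes_RW_R$, where

$$W_R=(I+\Lambda_R^{(n)}/n)\cdots(I+\Lambda_R^{(1)}/n).$$

Expand this product. Terms indexed by different subsets of the copies are orthogonal in mean square, because the factors are independent and centered. Thus

$$\mathbb E\|W_R-I-\Lambda_R\|_F^2\le\sum_{j\ge2}\binom nj(C/n)^{2j}\le C/n^2 .$$

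By Markov's inequality and (8), with probability at least $0.98$,

$$\sum_R\big(\xi_R^2+\|W_R-I-\Lambda_R\|\big)\le Cp/n\qquad\text{and}\qquad\|W\psi-\psi\|\le C\sqrt{p/n}.$$

When $n\ge Cp$, the first bound implies $\xi_R\le\eta$ and $\|W_R-I\|\le1/2$ for every $R$. Together with (6), it gives $\sum_R\|T_RW_R^{-1}-I\|\le Cp/n$. Therefore

$$\Big\|\bigotimes_RT_RW_R^{-1}-I\Big\|\le e^{Cp/n}-1,\qquad\text{and so}\qquad\Big\|\Big(\bigotimes_RT_R\Big)\psi-\psi\Big\|\le C\sqrt{p/n}\le\varepsilon .$$

In particular $\widehat A_V\ne0$. The trace distance between the two pure states equals the distance from $\psi$ to the line through $\widehat A_V$, which proves (c).

The same product bound shows that it is enough to compute each tensor to precision $\varepsilon/(Cp)$. ∎

## Supplementary Appendix E: Proof of Proposition 5

Let $Z=\operatorname{diag}(e^{\mathrm i\theta},1,\dots,1)$. For $\omega\in\{0,1\}^E$, let $\psi_\omega=\bigotimes_e(Z^{\omega_e}\otimes I)\phi/\sqrt D$, where each site holds its $\Delta$ half-edges. Every tensor is a unitary divided by $\sqrt m$, so (1) holds.

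For small $\varepsilon$, choose $\theta$ so that the two possible states of an edge have squared overlap $1-\gamma$, with $\gamma=100\varepsilon^2/|E|$. If $\omega$ and $\omega'$ differ on at least $|E|/10$ edges, their states are at trace distance at least $(1-e^{-10\varepsilon^2})^{1/2}>2\varepsilon$.

Draw $\omega$ uniformly, and decode the output of the procedure to the nearest $\psi_{\omega'}$. The expected fraction of wrong bits is at most $0.2$. By the Helstrom bound, each bit is wrong with probability at least

$$\tfrac12\big(1-\sqrt{1-(1-\gamma)^n}\big)\ge\tfrac12\big(1-\sqrt{n\gamma}\big).$$

Hence $n\gamma\ge0.36$, which gives the claim. ∎

## Supplementary Appendix F: Proof of Proposition 6

We first exhibit tensors for which a cube is injective. Put $q=\lceil\log_mD\rceil$. Split each axis-parallel line of the cube into two half-lines of $kq$ sites. Each half-line meets one boundary edge in its own direction. Let the tensors copy the value of that edge along the half-line, and force the middle edge of each line to equal $1$.

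Assign the site $x$ to the direction $j\equiv\sum_ix_i\pmod k$. Each half-line then has $q$ sites assigned to its direction. Let these sites output the $q$ base-$m$ digits that encode its value. Distinct boundary values give distinct basis vectors, so this $A_R$ is injective.

Consequently some maximal minor $f$ of $A_R$ is a nonzero polynomial in the entries of the tensors. It is homogeneous, of a bounded degree $d$. Distinct monomials in standard complex Gaussians are orthogonal, so

$$\mathbb E|f(A^0+\sigma Z)|^2\ge\sigma^{2d}\,\mathbb E|f(Z)|^2 .$$

Carbery and Wright (2001) proved that a nonzero real polynomial $h$ of degree at most $j$ in independent Gaussians satisfies $\Pr(|h|\le\alpha\,\mathbb E|h|)\le c_0\,j\,\alpha^{1/j}$, where $c_0$ is absolute. Apply this to $h=|f|^2$ and take a union bound over the $p$ cells. With probability at least $0.995$, every cell has $|f|\ge(\sigma/p)^c$.

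With the same probability, every unnormalized tensor has norm at most $p^c$. A square matrix of bounded size with such a determinant and such entries has smallest singular value at least $(\sigma/p)^{c'}$. This bound passes to $A_R$, and normalizing the tensors changes only the exponent. Proposition 4 completes the proof. ∎

## Supplementary Appendix G: Proof of Proposition 7

Here the exponent in $C$ depends on $m$ and $\Delta$. Fix $b$, with neighbors $a,a'$ as in the statement. Let $T$ and $T'$ be their closed neighborhoods with $b$ removed. These sets are disjoint. Let $\mu$ be the law of $Y$ on $U=\{b\}\cup T\cup T'$, viewed as a vector. With probability at least $0.9$, the empirical laws on all these sets, and on all closed neighborhoods, have error at most $\delta=C\sqrt{(\log p)/n}$.

Let $\mathcal D$ be the set of operators $M_bfM_b^{-1}$ on site $b$ with $f$ diagonal. We use two facts.

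(i) For $Z\in\mathcal D$ there are operators $Z_T$ on $T$ and $Z_{T'}$ on $T'$, of norm at most $C\|Z\|$, with $Z\mu=Z_T\mu=Z_{T'}\mu$.

(ii) Every operator $O$ on site $b$ satisfies $\|O\mu\|\ge\|O\|/C$.

Since the $M_v$ are well conditioned, it suffices to check these when $Y=X$. The law on $U$ is then

$$h(x_a;x_{T\setminus a})\,\Phi_{ab}(x_a,x_b)\,h'(x_{U\setminus a}),$$

where $h$ is the product of the other potentials at $a$. Every configuration on $U$ has probability at least $1/C$, so $h$ and $h'$ take values in $[1/C,C]$. For each value of $x_{T\setminus a}$, regard $h$ as a diagonal matrix and let $Z_T$ act on site $a$ as $h\Phi_{ab}f\Phi_{ab}^{-1}h^{-1}$. The same construction at $a'$ gives (i). Fixing all coordinates except $x_a$ and $x_b$ leaves a matrix with singular values at least $1/C$, which gives (ii).

*Estimating $M_b$.* Let $N$ range over a grid of mesh $1/C$ of matrices with $\|N\|,\|N^{-1}\|\le K$, where $K=2m\kappa$. Put $O^0=N\operatorname{diag}(1,\dots,m)N^{-1}$. For each $N$, seek $O$ on $b$ and $O'$ on $T$ with

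$$\|O-O^0\|\le\frac1{4K^2},\qquad\|O'\|\le C,\qquad\|(O\otimes I-I\otimes O')\widehat\mu\|\le C\delta .$$

This is a convex problem of bounded dimension. By (i), it is feasible with slack at the grid point nearest to $M_b$.

Take any solution, and any $Z\in\mathcal D$ of norm one. Operators on disjoint sets commute, so up to errors of norm $C\delta$,

$$OZ\mu=Z_{T'}O\mu\approx Z_{T'}O'\mu=O'Z\mu=ZO'\mu\approx ZO\mu .$$

By (ii), $\|OZ-ZO\|\le C\delta$. Taking $Z$ proportional to $M_b|i\rangle\langle i|M_b^{-1}$ for each $i$ shows that $O$ is within $C\delta$ of an element of $\mathcal D$.

On each circle $|z-i|=1/2$, for $i=1,\dots,m$, the resolvent of $O$ is at most $4K^2$ and the Riesz projector has rank one. When $n\ge C\log p$, these projectors are therefore within $C\delta$ of the matrices $M_b|i\rangle\langle i|M_b^{-1}$, in some order. Scale a vector in the range of each to have sum one, and project it onto the probability simplex. This recovers the columns of $M_b$ to within $C\delta$.

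*Estimating the potentials.* Applying the $\widehat M_v^{-1}$ to the empirical laws gives the law of $X$ on every closed neighborhood to within $C\delta$. Write

$$\log\Pr(X=x)=\text{const}+\sum_v\theta_v(x_v)+\sum_{uv\in E}\theta_{uv}(x_u,x_v),$$

where each $\theta$ vanishes when one of its arguments equals $1$. Then $\theta_u$ is a log odds, and $\theta_{uv}$ is a log odds ratio, of the law on the closed neighborhood of $u$ with the other coordinates set to $1$. The probabilities involved are at least $1/C$, so each $\theta$ is estimated to within $C\delta$. Summing the errors of the $O(p)$ potentials and emission matrices gives total variation distance at most $Cp\delta$. ∎

## References

Anshu, A. and Arunachalam, S. (2024). A survey on the complexity of learning quantum states. *Nature Reviews Physics* **6**, 59–69.

Bakshi, A., Liu, A., Moitra, A. and Tang, E. (2024). Learning quantum Hamiltonians at any temperature in polynomial time. *Proceedings of STOC*.

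Baumgratz, T., Gross, D., Cramer, M. and Plenio, M.B. (2013). Scalable reconstruction of density matrices. *Physical Review Letters* **111**, 020401.

Bergamaschi, T. (2026). The stationarity test: a framework for learning quantum many-body systems from their thermal states. arXiv:2610.01074.

Besag, J. (1975). Statistical analysis of non-lattice data. *The Statistician* **24**, 179–195.

Bresler, G., Mossel, E. and Sly, A. (2013). Reconstruction of Markov random fields from samples: some observations and algorithms. *SIAM Journal on Computing* **42**, 563–578.

Carbery, A. and Wright, J. (2001). Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Mathematical Research Letters* **8**, 233–248.

Chaganty, A.T. and Liang, P. (2014). Estimating latent-variable graphical models using moments and likelihoods. *Proceedings of ICML*.

Chen, C.-F., Anshu, A. and Nguyen, Q.T. (2025). Learning quantum Gibbs states locally and efficiently. arXiv:2504.02706.

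Comets, F. and Janžura, M. (1998). A central limit theorem for conditionally centred random fields with an application to Markov fields. *Journal of Applied Probability* **35**, 608–621.

Cramer, M., Plenio, M.B., Flammia, S.T., et al. (2010). Efficient quantum state tomography. *Nature Communications* **1**, 149.

Goel, S., Kane, D.M. and Klivans, A.R. (2019). Learning Ising models with independent failures. *Proceedings of COLT*.

Harley, D., Witteveen, F. and Malz, D. (2025). Computational complexity of injective projected entangled pair states. Preprint.

Hsu, D., Kakade, S.M. and Zhang, T. (2012). A spectral algorithm for learning hidden Markov models. *Journal of Computer and System Sciences* **78**, 1460–1480.

Huang, H.-Y., Kueng, R. and Preskill, J. (2020). Predicting many properties of a quantum system from very few measurements. *Nature Physics* **16**, 1050–1057.

Jia, Y. and Capel, A. (2024). A generic quantum Wielandt's inequality. *Quantum* **8**, 1331.

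Kim, H.-S., Kim, I.H. and Ranard, D. (2024). Learning state preparation circuits for quantum phases of matter. Preprint.

Landau, Z. and Liu, Y. (2025). Learning quantum states prepared by shallow circuits in polynomial time. *Proceedings of STOC*.

Molnár, A., Garre-Rubio, J., Pérez-García, D., Schuch, N. and Cirac, J.I. (2018). Normal projected entangled pair states generating the same state. *New Journal of Physics* **20**, 113017.

Mossel, E. and Roch, S. (2006). Learning nonsingular phylogenies and hidden Markov models. *Annals of Applied Probability* **16**, 583–614.

Pérez-García, D., Verstraete, F., Cirac, J.I. and Wolf, M.M. (2008). PEPS as unique ground states of local Hamiltonians. *Quantum Information and Computation* **8**, 650–663.

Verstraete, F. and Cirac, J.I. (2004). Renormalization algorithms for quantum-many body systems in two and higher dimensions. arXiv:cond-mat/0407066.

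Wang, P., Chao, D.L. and Hsu, L. (2009). Learning networks from high dimensional binary data: An application to genomic instability data. arXiv:0908.3882.
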